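\documentclass[leqno]{amsart}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\im}{\operatorname{Im}}

\title[An almost uniform spectral gap in $\mathrm{SU}(2)$]{The spectral gap conjecture in $\mathrm{SU}(2)$ up to\\an arbitrarily small power of the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Gamburd, Jakobson, and Sarnak predicts that, for $n\ge2$, a Haar-random $n$-tuple in $\mathrm{SU}(2)$ has a spectral gap that is uniform over all nontrivial irreducible representations. Varj\'u obtained the lower bound $c(\log d)^{-2}$ in dimension $d$. In this paper, we prove that almost every tuple, already for $n=2$, satisfies the lower bound $c_\varepsilon(\log d)^{-\varepsilon}$ for every $\varepsilon>0$. We deduce that the associated random walk equidistributes at the rate $\exp(-l^{1-\varepsilon})$. The conjecture itself, which is the case $\varepsilon=0$, remains open.
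\end{abstract}
\maketitle

\section{Introduction}
Let $\pi_d$ denote the irreducible representation of $\mathrm{SU}(2)$ of dimension $d$. A tuple $(g_1,\dots,g_n)$ has a \textit{spectral gap} if $\max_i\|\pi_d(g_i)v-v\|$ is bounded away from zero over all $d\ge2$ and all unit vectors $v$. The \textit{spectral gap conjecture} of Gamburd, Jakobson, and Sarnak \cite{GJS} states that this is the case for almost every tuple as soon as $n\ge2$.

The first tuples with a spectral gap were arithmetic \cite{Dr,LPS,GJS}. Bourgain and Gamburd \cite{BG} treated all tuples with algebraic entries that generate a dense subgroup, and Benoist and de Saxc\'e \cite{BS} extended their theorem to compact simple Lie groups. These proofs need words of length $l$ to stay $e^{-Cl}$ away from the identity, whereas the bound of Kaloshin and Rodnianski \cite{KR} for random pairs is $e^{-Cl^2}$.

For random tuples, the conjecture obeys a zero-one law, due to Fisher \cite{Fi} for $n\ge3$ and to Pikhurko and Sakamoto \cite{PS} for $n=2$. These laws give no lower bound on the gap. Such bounds come from the Solovay--Kitaev argument (see \cite{DN,Do}) and from the work of Varj\'u \cite[Theorem~6]{Va}, who showed that the averaging operator of any tuple generating a dense subgroup has gap at least $c(\log d)^{-2}$ in $\pi_d$. As far as we know, all published bounds for random tuples lose a fixed power of $\log d$.

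In this paper, we show that the power can be taken arbitrarily small.

\begin{theorem}\label{mainthm}
Let $n\ge2$. For almost every $(g_1,\dots,g_n)\in\mathrm{SU}(2)^n$ and every $\varepsilon>0$, there is $c>0$ such that
\[
\max_i\|\pi_d(g_i)v-v\|\ge c(\log d)^{-\varepsilon}\|v\|
\]
for all $d\ge2$ and all vectors $v$.
\end{theorem}

It suffices to treat pairs, and for these we prove a stronger statement that compares any two scales. Put $\mu=\frac12\delta_1+\frac18\sum_{i=1}^2(\delta_{g_i}+\delta_{g_i^{-1}})$, and for $B\ge1$ let
\[
\lambda(B)=\min_{2\le d\le e^B}\bigl(1-\|\pi_d(\mu)\|\bigr).
\]

\begin{theorem}\label{local}
For almost every pair and every $\varepsilon>0$, there is $c>0$ such that $\lambda(MB)\ge cM^{-\varepsilon}\lambda(B)$ for all $M,B\ge1$.
\end{theorem}

Our argument deforms the pair in three directions and follows the Taylor coefficients of a random word up to order $k$. At precision $e^{-B}$ these can hold about $k^3B$ units of entropy. Assuming that $\lambda$ decays like a power, we show that the walk acquires $k^{5/2}B$ units at the rate $\lambda(B)$, which is much faster than $\lambda(k^{5/2}B)$. For a random pair, words with different Taylor coefficients rarely have very close values. This produces unexpectedly short words near the identity, and their commutators give a better gap than the one assumed.

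Commutators and conjugates of elements near the identity are the basic tools of the Solovay--Kitaev argument; see in particular Kuperberg \cite{Ku}. The point of Section~\ref{sec:tools} is to perform these operations without leaving an almost invariant set. We also use the flattening method of \cite{BG,BS}, an argument of Lindenstrauss and Varj\'u \cite{LV} for first derivatives, and a sublevel set estimate in the spirit of \cite{KR}.

Finally, we obtain an almost exponential rate of equidistribution. Varj\'u's bound gives the rate $\exp(-cl^{1/3})$ (see Borda \cite{Bo}), and the conjecture would give $e^{-cl}$.

\begin{theorem}\label{equi}
For almost every pair and every $\varepsilon\in(0,1)$, there is $C$ such that
\[
\Bigl|\int\phi\,d\mu^{*l}-\int\phi(x)\,dx\Bigr|\le C\exp(-l^{1-\varepsilon})
\]
for all $l\ge1$ and all $1$-Lipschitz functions $\phi$ on $\mathrm{SU}(2)$.
\end{theorem}

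\section{Preliminaries}
We identify $K=\mathrm{SU}(2)$ with the unit quaternions, and its Lie algebra $\kk$ with $\im\mathbb H$, equipped with the cross product. Let $F$ be the free group on $\gamma_1,\gamma_2$. We regard $\mu$ also as a measure on $F$, and write $\mu^l$ for its convolution powers. In a unitary representation of $F$, the measure $\mu$ acts as a positive contraction, and we put
\[
\E(v)=\langle v-\mu v,v\rangle=\tfrac18\textstyle\sum_i\|\gamma_iv-v\|^2.
\]
In particular, Theorem~\ref{local} with $B=1$ implies Theorem~\ref{mainthm}.

For a measure $\nu$ on $K$, let $\nu_r$ be its convolution with the normalized indicator function of the ball of radius $r$. We recall the flattening lemma.

\begin{theorem}[Benoist--de Saxc\'e, Lemma 2.5 in \cite{BS}]\label{flat}
For $\alpha,\kappa>0$ there is $\epsilon>0$ such that the following holds for small $r$. Let $\nu$ be a symmetric probability measure on $K$ with $\|\nu_r\|_2^2\ge r^{-\alpha}$. Suppose that, for all $r'\ge r$, the measure $\nu*\nu$ gives mass at most $r^{-\epsilon}r'^{\kappa}$ to the $r'$-neighborhood of every proper closed connected subgroup. Then $\|\nu_r*\nu_r\|_2\le r^\epsilon\|\nu_r\|_2$.
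\end{theorem}

\begin{lemma}\label{BGlemma}
For $\kappa\in(0,1]$ there is $c>0$ such that the following holds for small $r$. If a symmetric probability measure $\nu$ gives mass at most $r'^\kappa$ to the $r'$-neighborhood of every coset of a circle subgroup, for all $r'\in[r,r^c]$, then $\|\pi_d(\nu)\|\le r^c$ for $r^{-1/4}\le d\le r^{-1/2}$.
\end{lemma}

\begin{proof}
The hypothesis passes to convolution powers of $\nu$. Take $c\le\epsilon$ and apply Theorem~\ref{flat} repeatedly. This gives a bounded $j$ with $\|(\nu^{*j})_r\|_2^2\le r^{-1/8}$. By Parseval's identity, $d\|\pi_d(\nu)\|^{2j}\le Cr^{-1/8}$ for $d\le r^{-1/2}$.
\end{proof}

\begin{lemma}\label{doubling}
If the pair generates a dense subgroup, then $\lambda(2B)\ge c\lambda(B)$ for all $B\ge1$.
\end{lemma}

\begin{proof}
Since $\lambda>0$, we may assume that $B$ is large. Let $l=\lceil10B/\lambda(B)\rceil$. The Fourier expansion of a smooth bump function shows that, for $r'\ge e^{-B/10}$, the $r'$-neighborhood of a coset of a circle has $\mu^l$-mass $O(r'^2)$. So Lemma~\ref{BGlemma} applies to $\mu^l$ with $r=e^{-4B}$ and $\kappa=1/40$.
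\end{proof}

Apart from density, the following lemma is the only property of random pairs that we use.

\begin{lemma}\label{generic}
For almost every $g\in K^2$ and every $k\ge1$, the following holds for all large $n$ and all $l\le e^{\sqrt n}$. The words $w$ such that $|w(g)-1|\le e^{-6kn}$, while some Taylor coefficient of order at most $k$ of $X\mapsto w(\exp(X)g)-1$, $X\in\kk^2$, has modulus at least $e^{-n}$, have $\mu^l$-mass at most $e^{-n}$.
\end{lemma}

\begin{proof}
Fix $w$ of length at most $e^{\sqrt n}$, and suppose that both conditions hold at $g$. Then $|X^j\phi(g)|\ge ce^{-n}$ for some $1\le j\le k$, some real coordinate $\phi$ of $w-1$, and some $X$ in a finite set of invariant vector fields depending only on $k$. As $|X^{j+1}\phi|\le e^{o(n)}$, this lower bound persists up to a factor $2$ along any segment of length $e^{-2n}$ of the flow of $X$ through $g$. By van der Corput's sublevel set estimate, the part of that segment where $|\phi|\le e^{-6kn}$ has length $O(e^{-5n})$. The flow preserves the Haar measure, so the set of such $g$ has measure $O(e^{-3n})$. We conclude by Markov's inequality and the Borel--Cantelli lemma.
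\end{proof}

Until the end of Section~\ref{sec:proof}, we fix a pair $g$ that generates a dense subgroup and satisfies Lemma~\ref{generic}, and we suppose that Theorem~\ref{local} fails for $g$. Let $\theta_0>0$ be the infimum of the exponents $\varepsilon$ for which its conclusion holds. This is finite by Lemma~\ref{doubling}. Choose $\eta\in(0,\theta_0/2)$ so small that $\theta=\theta_0-\eta$ satisfies
\begin{equation}\label{eta}
2\eta(2+\theta)\le\eta':=\min(\theta,\theta^2)/100.
\end{equation}
There are intervals $[B_j,B_j']$ such that the ratio of the values of $\lambda(B)B^\theta$ at $B_j'$ and at $B_j$ tends to $0$. Let $T=T_j$ minimize this function on $[B_j,B_j']$ up to a factor $2$, and put $\lambda_*=\lambda(T)$. Lemma~\ref{doubling} gives $T/B_j\to\infty$. Hence, for each fixed $u\in(0,1]$ and all large $j$,
\begin{equation}\label{power}
\tfrac12u^{-\theta}\le\lambda(uT)/\lambda_*\le Cu^{-\theta-2\eta}.
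\end{equation}
Moreover, $\lambda_*\to0$ and $\lambda_*\ge T^{-C}$.

We take all limits in $j$ along a free ultrafilter. We put $\delta=e^{-T}$ and write $x\lesssim y$ for $x\le e^{o(T)}y$. Sets, functions and measures vary with $T$, so an estimate proved for every choice of them is uniform. Exponents of $\delta$ and parameters such as $k,L,M,N$ are fixed. The constants $c,C$ may depend on $g$ and $\eta$, but not on these parameters. For $L>0$ we put
\[
\mu_L=\mu^{\lceil LT/\lambda_*\rceil}.
\]
All words below have length $T^{O(1)}$.

Next we introduce Taylor coefficients. Choose a linear map $t\mapsto X(t)$ from $\R^3$ onto a complement in $\kk^2$ of the three-dimensional space of coboundaries $\{(Y-\Ad(g_i)Y)_i:Y\in\kk\}$. Each word gives a $K$-valued function
\[
w(t)=w(\exp(X(t))g)=\textstyle\sum_{\alpha\in\N^3}w_\alpha t^\alpha,\qquad |w_\alpha|\le T^{O(|\alpha|)}.
\]
A \textit{weight} is $s\in(0,\infty)^3$ or $s=\infty$. Let $\|\phi\|_s$ be the supremum of $|\phi|$ on the real box $|t_i|\le\delta^{s_i}$, so that $\|\phi\|_\infty=|\phi(0)|$. The distance $\|w-w'\|_s$ is bi-invariant. Up to an error smaller than any prescribed power of $\delta$, a word agrees on the box with a Taylor polynomial of bounded degree. Up to such an error, $\|w-w'\|_s$ is therefore comparable to $\max_\alpha|w_\alpha-w'_\alpha|\delta^{\alpha\cdot s}$.

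A \textit{profile} is a finitely supported function $b\colon\N^3\to[0,\infty)$ that is non-increasing in each variable. Let $[k,B]$ denote the profile equal to $B$ for $|\alpha|\le k$ and to $0$ otherwise. We work in the ring $R$ of polynomials in $t$ over $\mathbb H$, truncated at a fixed degree beyond the supports of the profiles in question. Put
\[
I_b=\{\phi\in R:|\phi_\alpha|\le\delta^{b_\alpha}\text{ for all }\alpha\}.
\]
Multiplication on either side by an element with coefficients $\lesssim1$ maps $I_b$ into $e^{o(T)}I_b$. We partition $R$ into dyadic boxes comparable to $I_b$, called \textit{$b$-cells}, in such a way that larger profiles give finer partitions.

\begin{definition}
Let $H(L,b)=-\lim T^{-1}\log\max_Q\mu_L(Q)$, where $Q$ ranges over the $b$-cells. We say that $b$ \textit{carries $N$ at rate $\rho$} if $H(N'/\rho,b)\ge N'$ for all $0<N'\le N$.
\end{definition}

The quantity $H(L,b)$ is non-decreasing in $L$ and in $b$. The following lemma is a finite-scale version of an argument in \cite[Section~3]{LV}.

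\begin{lemma}\label{first}
Let $B\le1/10$ and $b\le[1,B]$, and put $h=3\sum_\alpha b_\alpha$. Then the words meet $\lesssim\delta^{-h}$ of the $b$-cells, and $H(CB^{1+\theta},b)\ge h$. In particular, $[0,B]$ carries $B$ at rate $cB^{-\theta}$.
\end{lemma}

\begin{proof}
Put $\partial w=(w_{e_i}w_0^{-1})_{i\le3}$. Then $w\mapsto(w_0,\partial w)$ is a homomorphism to $K\ltimes\kk^3$, and $|\partial w|\lesssim1$, which gives the first assertion. Put $r=\delta^B$ and $\lambda=\lambda(10BT)$. The Fourier transform in $\kk^3$ decomposes the left regular representation of $K\ltimes\kk^3$ into the representations
\[
\pi^\xi(w)\phi(x)=e^{-i\langle\Ad(x)\xi,\partial w\rangle}\phi(w_0^{-1}x),\qquad\xi\in\kk^3,\quad\phi\in L^2(K),
\]
with forms $\E_\xi$. The right translation $\phi^v(x)=\phi(xv)$ intertwines $\pi^\xi$ with $\pi^{\Ad(v)\xi}$. Let $\operatorname{Lip}\phi=\sup_v\|\phi^v-\phi\|_2/|v-1|$. If $\operatorname{Lip}\phi\le2r^{-9}$, then the components of $\phi$ with $d>r^{-10}$ have total norm $o(1)$, so
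\begin{equation}\label{poincare}
\|\phi-\textstyle\int\phi\|_2^2\le\E_0(\phi)/\lambda+o(1).
\end{equation}

We claim that $\E_\xi(\phi)\ge c\lambda$ if $|\xi|\ge1$, $\|\phi\|_2=1$ and $\operatorname{Lip}\phi\le r^{-9}$. Suppose that $\E_\xi(\phi)\le\kappa^4\lambda$ for a small constant $\kappa$. Since $\E_0(|\phi|)\le\E_\xi(\phi)$, we have $\||\phi|-1\|_2=O(\kappa^2)$ by \eqref{poincare}. The orbit of $\xi$ is connected and has mean zero, so we can choose $v$ such that $\xi'=\xi-\Ad(v)\xi$ has norm $\omega=\kappa\sqrt\lambda$. Put $u=\phi/\max(1,|\phi|)$ and $\psi=u\,\overline{u^v}$. Then $\E_{\xi'}(\psi)\le4\kappa^4\lambda$, and so $\E_0(\psi)=O(\kappa^2\lambda)$. By \eqref{poincare}, $\psi$ is within $O(\kappa)$ of a constant $z$ with $|z|\ge1/2$. With $\chi_j(x)=\langle\Ad(x)\xi',\partial\gamma_j\rangle$, we obtain in $L^2(K)$
\[
\pi^{\xi'}(\gamma_j)\psi-\psi=\pi^0(\gamma_j)\psi-\psi-iz\chi_j+O(\kappa\omega).
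\]
The left-hand side is $O(\kappa\omega)$, so $(\chi_1,\chi_2)$ is within $O(\kappa\omega)$ of a coboundary. Project onto the finite-dimensional space of matrix coefficients of $\Ad$. There the distance to the coboundaries is at least $c\omega$, by the choice of $X(t)$. This proves the claim.

Let $\phi_1$ and $\phi_2$ be smooth probability densities on $K$ and $\kk^3$ that are bounded below by $cr^{-3}$ and $cr^{-9}$ on the balls of radius $r$. We take $\phi_1$ to be a bump function at scale $r$, and $\widehat{\phi_2}$ to be supported in $|\xi|\le1/r$. For such $\xi$ and $l=T^{O(1)}$ we have $\operatorname{Lip}(\pi^\xi(\mu^l)\phi_1)\le r^{-4}$. The claim thus applies to these iterates, after normalization, until their norm drops below $r^5$. Hence $\|\pi^\xi(\mu^l)\phi_1\|_2\le r^5$ for $1\le|\xi|\le1/r$ and $l=\lceil CBT/\lambda\rceil$. Likewise $\|\pi^0(\mu^l)\phi_1\|_2\le2$ by \eqref{poincare}, and this bounds the norms for $|\xi|\le1$.

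By Plancherel's theorem, $\|\mu^l*(\phi_1\otimes\phi_2)\|_2\le C$. Thus $\sum_Q\mu^l(Q)^2\lesssim r^{12}$, where $Q$ ranges over the $[1,B]$-cells, and $\mu^{2l}(Q)\lesssim r^{12}$ by the Cauchy--Schwarz inequality. Summing over the cells inside a $b$-cell and using \eqref{power} gives the second assertion. For the last one, apply the second with $N'$ in place of $B$.
\end{proof}

\section{Recurrent measures and commutators}\label{sec:tools}
A \textit{system} is a measure-preserving action of $F$ on a $\sigma$-finite space $Z$ together with a unit vector $f\ge0$ in $L^2(Z)$. Its \textit{energy} is $E=\lim\E(f)/\lambda_*$. Let $m$ be the probability measure with density $f^2$, and put $f_A=f\mathbf1_A$. We call $A$ \textit{large} if $m(A)\gtrsim1$. A walk that spreads slowly gives a system with small support, by the usual truncation argument.

\begin{lemma}\label{folner}
Let $F$ act linearly and preserve volume on a space of fixed dimension. Let $I$ be a symmetric convex body with $wI\subset e^{o(T)}I$ for all words $w$. Suppose that $\mu_L\{w:wa\in z+e^{o(T)}I\}\gtrsim\delta^N$ for some vectors $a,z$. Then there is a system of energy at most $2N/L$ such that $f$ is supported in $\bigcup_ww(a+I)$ and in a union of $\lesssim\delta^{-2N}$ translates of $I$.
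\end{lemma}

\begin{proof}
Let $u=\mu_L\mathbf1_{a+I}$. Then $\|u\|_1=|I|$ and $\|u\|_2^2\gtrsim\delta^{2N}|I|$. The sequence $\langle\mu^j\mathbf1_{a+I},\mathbf1_{a+I}\rangle$ is log-convex, so $\E(u)\le(N/L+o(1))\lambda_*\|u\|_2^2$. Put $\kappa=\|u\|_2^2/(4\|u\|_1)\gtrsim\delta^{2N}$ and $f=(u-\kappa)_+$. Then $\E(f)\le\E(u)$ and $\|f\|_2^2\ge\|u\|_2^2/2$. If $u(x)>\kappa$, then $\mu_L\{w:wa\in x+e^{o(T)}I\}>\kappa$, which gives the covering bound. It remains to normalize $f$.
\end{proof}

We apply this to left multiplication on $R$, with $a=1$ and $I=I_b$, where $b_0>0$. We call the result a \textit{$b$-system}. Its \textit{size} is $\lim T^{-1}\log$ of the number of $b$-cells meeting the support of $f$. Thus:
\begin{equation}\label{fail}
\begin{gathered}
\text{if $b$ does not carry $N$ at rate $\rho$, then there is a $b$-system}\\
\text{of energy at most $2\rho$ and size at most $2N$.}
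\end{gathered}
\end{equation}
To bound the size from below, we construct measures that return every large set to itself. From now on, measures on $F$ have total mass at most $1$, and $\check\sigma$ is the image of $\sigma$ under inversion.

\begin{definition}
Let $Y\subset Z$ be large. A measure $\sigma$ has \textit{cost $\tau$ on $Y$} if $\langle\sigma f_A,f_A\rangle\gtrsim\delta^\tau$ for every large $A\subset Y$.
\end{definition}

\begin{lemma}\label{cost}
The following hold in every system of finite energy $E$.
\begin{itemize}
\item[(i)] For $0<\kappa\le1/4$ there is $Y$ with $m(Y)\ge1-3\kappa$ on which every $\mu_L$ has cost $EL/\kappa$.
\item[(ii)] A measure of cost $\tau$ still has cost $\tau$ after a part of mass $\lesssim\delta^N$ is removed, if $N>\tau$.
\item[(iii)] If a sum of boundedly many measures has cost $\tau$ on $Y$, then one of them has cost $\tau$ on a large subset of $Y$.
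\item[(iv)] Let $\sigma=\sum_zp_z\sigma_z$, where $p_z\ge0$ and $\sum p_z\le1$. If $\sigma$ and $\sigma'$ have costs $\tau$ and $\tau'$ on $Y$, then the image of the measure $p_z\,\sigma_z(u_1)\,\sigma_z(u_2)\,\sigma'(\zeta)$ under $(z,u_1,u_2,\zeta)\mapsto\zeta u_1u_2^{-1}\zeta^{-1}$ has cost $2\tau+2\tau'$ on $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $P$ be the spectral projection of $\mu$ for $[1-\E(f)/\kappa,1]$, so that $\|f-Pf\|^2\le\kappa$. Let $U$ be the union of a maximal disjoint family of sets $A$ with $\|Pf_A\|<\kappa m(A)$. Then $\|Pf_U\|\le\kappa$, so $m(U)=\langle f_U,f\rangle\le\kappa+\sqrt{\kappa m(U)}$. Hence $m(U)\le3\kappa$. For $A\subset Y=Z\setminus U$ we have $\langle\mu^lf_A,f_A\rangle\ge(1-\E(f)/\kappa)^l\kappa^2m(A)^2$.

(ii) This follows from $\langle wf_A,f_A\rangle\le1$.

(iii) If the first summand fails on a large set $A$, then it fails by the same margin on all subsets of $A$. So the sum of the others has cost $\tau$ on $A$, and we repeat the argument.

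(iv) Let $A\subset Y$ be large, and let $\kappa$ be a median on $A$, with respect to $m$, of the ratio $(\check\sigma'f_A)/f$. The definition of cost, applied to the part of $A$ where the ratio is at most $\kappa$, gives $\kappa\gtrsim\delta^{\tau'}$. Thus $\check\sigma'f_A\gtrsim\delta^{\tau'}f_{A'}$ pointwise for a large $A'\subset A$. The quantity to be estimated is
\[
\sum_{z,\zeta}p_z\sigma'(\zeta)\|\check\sigma_z\zeta^{-1}f_A\|^2\ge\|\check\sigma\check\sigma'f_A\|^2\gtrsim\delta^{2\tau'}\langle\check\sigma f_{A'},f_{A'}\rangle^2\gtrsim\delta^{2\tau+2\tau'}.\qedhere
\]
\end{proof}

Unless stated otherwise, $Y$ is the set given by (i) with $\kappa=1/4$.

\begin{lemma}\label{branch}
Consider a $b$-system, a large set $Y$, and profiles $b^1\le\dots\le b^{J+1}\le b$. Suppose that for each $j\le J$ there is a measure $\sigma_j$ of cost $N/10$ on $Y$ that is supported on $1+e^{o(T)}I_{b^j}$ and gives mass $\lesssim\delta^N$ to every $b^{j+1}$-cell. Then the system has size at least $0.9JN$.
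\end{lemma}

\begin{proof}
Apply the pigeonhole principle for $j=J,\dots,1$ in turn, each time discarding whole $b^j$-cells. We obtain a large $A\subset Y\cap\{f>0\}$ and numbers $n_j$ such that every $b^j$-cell meeting $A$ contains between $n_j$ and $2n_j$ of the $b^{j+1}$-cells meeting $A$.

The points of $A$ and their inverses have coefficients $\lesssim1$. So, for two $b^{j+1}$-cells $Q,Q'$, the words mapping a point of $A\cap Q$ into $Q'$ lie in $\lesssim1$ of the $b^{j+1}$-cells, and have $\sigma_j$-mass $\lesssim\delta^N$. This mass vanishes unless $Q-Q'$ meets $e^{o(T)}I_{b^j}$, which leaves $\lesssim n_j$ choices of $Q'$ meeting $A$ for each $Q$, and conversely. Schur's test gives $\langle\sigma_jf_A,f_A\rangle\lesssim\delta^Nn_j$. Hence $n_j\gtrsim\delta^{-0.9N}$, and $A$ meets at least $\prod n_j$ of the $b$-cells.
\end{proof}

We now fix a weight $s$ and write $\|\cdot\|=\|\cdot\|_s$ for functions of $t$. Below, $p$ and $q$ denote nonzero $\kk$-valued polynomials of bounded degree, and $z$ is an arbitrary function. We call $\mu_L$ an \textit{$(N,\Delta)$-block} if, for all $p,q,z$,
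\[
\mu_L\bigl\{w:\|(wpw^{-1})\times q-z\|\lesssim\delta^\Delta\|p\|\|q\|\bigr\}\lesssim\delta^N.
\]

\begin{lemma}\label{block}
If the profile $b_\alpha=(B-\alpha\cdot s)_+$ carries $13N$ at rate $\rho$, then $\mu_{13N/\rho}$ is an $(N,3B)$-block.
\end{lemma}

\begin{proof}
Put $L=13N/\rho$ and $r=\delta^{3B/2}$, and suppose that the estimate fails for some $p,q,z$ with $\|p\|=\|q\|=1$. Choose a grid $\Gamma$ of bounded cardinality in the box such that every polynomial $\phi$ of degree at most $k_1$ satisfies $|\phi|\gtrsim\|\phi\|$, with a constant factor, at more than $4/5$ of the points of $\Gamma$. This is possible by the Remez inequality. We take $k_1$ large enough for all Taylor errors below to be negligible.

The points of a sphere of radius at most $1$ that lie within $r^2$ of a line are covered by two balls of radius $O(r)$. Apply this at the grid points where $|q|$ is bounded below. Among any three words in the exceptional set, there are two whose functions $wpw^{-1}$ are $\lesssim r$ apart at more than $1/5$ of the grid points, and hence in norm. So one ball of radius $\lesssim r$ contains $wpw^{-1}$ for a set of words of mass $\gtrsim\delta^N$. Lemma~\ref{folner}, applied to the orthogonal action on $\kk^\Gamma$, gives $f$ of energy at most $2N/L$. It is supported within $O(r)$ of the orbit of $p$, on $\lesssim\delta^{-2N}$ balls of radius $r$.

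Fix $t_0\in\Gamma$ at which $|p|$ is bounded below. Since $\E(f)\to0$ and $g$ generates a dense subgroup, the law under $m$ of the direction of $x(t_0)$ tends to the uniform measure on the sphere. Thus the invariant set $\Omega$ of pairs $(x,y)$ for which the angle between $x(t_0)$ and $y(t_0)$ lies in $[\pi/4,3\pi/4]$ has measure at least $1/2$ for $m\times m$. The normalization $f'$ of $(f\otimes f)\mathbf1_\Omega$ has energy at most $8N/L$. By Jensen's inequality, $\langle\mu_Lf',f'\rangle\gtrsim\delta^{8N}$.

Words are constant on the box up to $o(1)$. So if $f'(x,y)>0$, then $x\times y$ is within $o(1)$ of a polynomial of bounded degree with norm bounded below, and $|x\times y|$ is bounded below at more than $4/5$ of the grid points. Two words $w,w'$ that map $(x,y)$ to points $O(r)$ apart thus satisfy $|w\mp w'|=O(r)$ at these grid points, with a fixed sign. It follows that $\|w\mp w'\|=O(r)$, and so $w\mp w'\in e^{o(T)}I_b$. The support of $f'$ is covered by $\lesssim\delta^{-4N}$ balls of radius $r$, whence $\langle\mu_Lf',f'\rangle\lesssim\delta^{H(L,b)-4N}$. This gives $H(L,b)\le12N$, contrary to the hypothesis.
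\end{proof}

We say that precision $\Delta(N)$ is \textit{available} at $N$ if there is an $(N,\Delta(N))$-block of cost $N/1000$ on $Y$. The block of Lemma~\ref{block} has this cost if $E\le10^{-5}\rho$. In particular, Lemma~\ref{first} shows that, for every weight,
\begin{equation}\label{avail}
\text{precision $39N$ is available at $N$ if $N\le1/130$ and $E\le cN^{-\theta}$.}
\end{equation}

\begin{definition}
A measure $\sigma$ is a \textit{seed} of \textit{size} $N$, \textit{depth} $D>0$ and \textit{blur} $\beta$ if it has cost $N/10$ on $Y$, its support satisfies $\|w-1\|\lesssim\delta^D$, and for all $q,z$
\begin{equation}\label{seed}
\sigma\bigl\{w:\|\im w\times q-z\|\lesssim\delta^{D+\beta}\|q\|\bigr\}\lesssim\delta^N.
\end{equation}
\end{definition}

Taking $q$ constant, we see that a seed gives mass $\lesssim\delta^N$ to every ball of radius $\lesssim\delta^{D+\beta}$. Seeds arise in the following way. Take any measure on words $a$ with $\delta^{D+\beta}\lesssim\|a-1\|\lesssim\delta^D$, and draw $\zeta$ independently from an $(N,\Delta)$-block. The block estimate, with $p$ a Taylor polynomial of $\im a$, shows that
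\begin{equation}\label{conj}
\begin{gathered}
\text{the law of $\zeta a\zeta^{-1}$ is a seed of size $N$, depth $D$ and blur $\beta+\Delta$,}\\
\text{provided that it has cost $N/10$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{create}
Let $b\le b'$ be profiles that differ at a single index $\alpha$. Suppose that the words meet $\lesssim\delta^{-h}$ of the $b$-cells, that $H(L,b')\ge h+N$, and that $\mu_L$ has cost $N/40$. Let $u_1,u_2$ be distributed according to $\mu_L$, lie in the same $b$-cell, and be conditionally independent given this cell. Discard the pairs with $|(u_1-u_2)_\alpha|\le\delta^{b'_\alpha}$. If $\zeta$ is drawn independently from a block of cost $N/1000$, then the law of $\zeta u_1u_2^{-1}\zeta^{-1}$ has cost $N/10$.
\end{lemma}

\begin{proof}
Each $b$-cell contributes $\lesssim\delta^{h+N}$ to the discarded mass, so this mass is $\lesssim\delta^N$. Apply parts (iv) and (ii) of Lemma~\ref{cost}.
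\end{proof}

The key to our argument is that a commutator doubles the depth, while the size needs to grow only by a factor $9$.

\begin{lemma}\label{bracket}
Suppose that precision $\Delta(\cdot)$ is available at the sizes below.
\begin{itemize}
\item[(i)] A seed of size $N$, depth $D$ and blur $\beta$ gives a seed of size $9N$, depth $D$ and blur $\beta+\Delta(9N)$.
\item[(ii)] Consider $1\le j\le2^l$ seeds of size $N$, depths $D_1,\dots,D_j$ and blur $\beta$. If
\[
\beta^*:=\beta+\textstyle\sum_{i=1}^l2^{-i}\Delta(9^iN)<\min_iD_i,
\]
then there is a seed of size $9^lN$, depth $\sum D_i$ and blur $2^l\beta^*$.
\end{itemize}
Bounds of the form $\|w-1\|_{s'}\lesssim\delta^{D'}$ on the supports, for any other weight $s'$, are preserved in \textup{(i)}, and their exponents add in \textup{(ii)}.
\end{lemma}

\begin{proof}
Throughout, $\zeta$ is drawn from a $(9N,\Delta(9N))$-block of cost $0.009N$.

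(i) Draw $u_1,u_2$ from the seed. By Lemma~\ref{cost}(iv), the law of $\zeta u_1u_2^{-1}\zeta^{-1}$ has cost $0.218N$. The event $\|u_1-u_2\|\le\delta^{D+\beta}$ has mass $\lesssim\delta^N$, so we may discard it and apply \eqref{conj}.

(ii) First, let $\sigma,\sigma'$ be seeds of size $N$, depths $D,D'$ and blurs $\beta,\beta'$, with $\beta<D$. Draw $u_1,u_2$ from $\sigma'$ and $w_1,w_2$ from $\sigma$, and put
\[
a=u_1u_2^{-1},\qquad a^+=(w_1aw_1^{-1})(w_2aw_2^{-1})^{-1}.
\]
By Lemma~\ref{cost}(iv), the law of $w_1aw_1^{-1}$ has cost $0.4N$. By a second application, with $z=a$, the law of $\zeta a^+\zeta^{-1}$ has cost $0.818N$. The event $\|a-1\|\le\delta^{D'+\beta'}$ has mass $\lesssim\delta^N$. Outside it, we use the expansion
\[
w_1aw_1^{-1}-w_2aw_2^{-1}=2(\im w_1-\im w_2)\times\im a+O\bigl(e^{o(T)}\delta^{2D}\|a-1\|\bigr).
\]
Since $\beta<D$, it follows from \eqref{seed} that the event $\|a^+-1\|\le\delta^{D+\beta}\|a-1\|$ also has mass $\lesssim\delta^N$. As $0.818<0.9$, we may discard both events and apply \eqref{conj}. For every weight $s'$ we have $\|a^+-1\|_{s'}\le2\|w_1-w_2\|_{s'}\|a-1\|_{s'}$. We thus obtain a seed of size $9N$, depth $D+D'$ and blur $\beta+\beta'+\Delta(9N)$.

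Now place the $j$ seeds at the leftmost leaves of a binary tree of height $l$. Apply this construction at nodes with two occupied children, with the left child as $\sigma$, and apply (i) at nodes with one. The blur at height $i$ is at most $2^i\beta^*$. A left child at height $i$ with an occupied sibling has $2^i$ occupied leaves, so its depth exceeds its blur, as required.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
In this section, we derive a contradiction from \eqref{power}. The main step is the following proposition, whose point is that the rate does not depend on $k$. Put $c_0=10^{-5}$.

\begin{proposition}\label{jets}
There is $c_1\in(0,1]$ such that, for all $k\ge1$ and $0<B\le10^{-3}k^{-2}$, the profile $[k,B]$ carries $c_0k^{5/2}B$ at rate $c_1B^{-\theta}$.
\end{proposition}

We first deduce the theorem. The upper bound in \eqref{power} provides systems at many scales.

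\begin{lemma}\label{systems}
For $0<a\le1$ there are $B\in[ca^{1+2\eta/\theta},a]$ and a $[0,B]$-system of energy at most $Ca^{-\theta-2\eta}$ and size at most $B/5000$.
\end{lemma}

\begin{proof}
By \eqref{power}, some $\pi_d$ with $\log d\le aT$ has gap at most $Ca^{-\theta-2\eta}\lambda_*$, and $u=\lim T^{-1}\log d$ is at least $ca^{1+2\eta/\theta}$. Let $c'$ be the constant of Lemma~\ref{BGlemma} for $\kappa=10^{-6}$. Suppose that $[0,B]$ carries $10^{-4}B$ at rate $\rho$ for all $B=2^{-i}u\ge c'u/2$. Cosets of circles have the form $\{w:wpw^{-1}=z\}$. So, by Lemma~\ref{block} with $s=\infty$, their $\delta^{3B}$-neighborhoods have $\mu_{u/\rho}$-mass $\lesssim\delta^{10^{-4}B/13}$ for these $B$. Thus Lemma~\ref{BGlemma} applies to $\mu_{u/\rho}$ with $r=\delta^{3u}$, and $\pi_d$ has gap at least $c\rho\lambda_*$. This is impossible if $\rho$ is a large multiple of $a^{-\theta-2\eta}$. We conclude by \eqref{fail}.
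\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $k$ be large, and put
\[
y=k^{-2-\theta},\qquad M=k^{\theta/4},\qquad N=yk^{-2\theta}.
\]
We use the weight $s=\infty$. Define $B$ by $c_0k^{5/2}B=y$, and let $L=y/(c_1B^{-\theta})=Cy^{1+\theta}k^{-5\theta/2}$. Proposition~\ref{jets} gives $H(L,[k,B])\ge y$. Apply Lemma~\ref{generic} to $\mu_L*\mu_L$ with $n=\lceil yT\rceil$. A word with $|w_0-1|=O(\delta^{7ky})$ either lies in $1+e^{o(T)}I_{[k,B]}$ or belongs to the exceptional set of that lemma, so such words have mass $\lesssim\delta^y$. Since $\mu_L$ is symmetric, it follows that
\begin{equation}\label{sep}
H(L,[0,7ky])\ge y/2.
\end{equation}

We do not know at which depth the words separate, so we prepare a system for each possibility. Apply Lemma~\ref{systems} to the numbers $a_i=yM^{i/2}$, $i\ge0$, that do not exceed $7kyM^2$. Their number is bounded independently of $k$. By \eqref{eta}, we obtain $[0,B_i]$-systems $(Z_i,f_i)$ with
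\[
a_iM^{-1/2}\le B_i\le a_i,\qquad E_i\le Ck^{\eta'}a_i^{-\theta},\qquad\text{size at most }B_i/5000.
\]
Their product, with the function $\bigotimes f_i$, has energy at most $\sum E_i\le Ck^{\eta'}y^{-\theta}$. Apply Lemma~\ref{cost}(i) to each factor and to the product, obtaining sets $Y_i$ and $Y$. We take $\kappa$ to be a small constant, so that $Y\cap\prod Y_i$ is large. This changes only the constant in \eqref{avail}.

In the product, $\mu_L$ has cost $Ck^{\eta'-5\theta/2}y\le N/40$. Precision $39N$ is available at $N$, because $N^{-\theta}=k^{2\theta^2}y^{-\theta}$. By \eqref{sep}, Lemma~\ref{create} applies with $b=[0,y/12]$, $b'=[0,7ky]$ and $h=y/4$. Split the resulting measure into boundedly many parts according to the conditions $\delta^{D+N}\lesssim\|u_1-u_2\|\lesssim\delta^D$, where $y/12\le D\le7ky$. By Lemma~\ref{cost}(iii) and \eqref{conj}, one part $\sigma$ is a seed of size $N$, depth $D$ and blur $40N$ on a large set $Y'\subset Y\cap\prod Y_i$.

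Choose $i$ with $MD\le B_i\le M^2D$. Let $Y_i'\subset Y_i$ be the set of points over which the fiber of $Y'$ has measure at least $m(Y')/2$. This set is large. If $A\subset Y_i'$ is large, then so is its preimage $\tilde A$ in $Y'$, and for every word
\[
\langle wf_{\tilde A},f_{\tilde A}\rangle\le\langle w(f_i)_A,(f_i)_A\rangle.
\]
Hence $\sigma$ is a seed on $Y_i'$ in the $i$-th system, in which we work from now on.

We have $E_i\le Ck^{\eta'}M^{-\theta}D^{-\theta}$. Since $\eta'<\theta^2/4$, \eqref{avail} applies at all sizes up to $D$. For $1\le j\le M^2$, apply Lemma~\ref{bracket}(ii) to $j$ copies of $\sigma$, with $M^2\le2^l<2M^2$. The resulting size and blur are at most $CM^7N=Cyk^{-\theta/4}\le D/1000$. Then apply Lemma~\ref{bracket}(i) until the size lies in $[D/1000,9D/1000]$, which adds at most $0.4D$ to the blur. We obtain seeds of a common size at least $D/1000$, of depth $jD$, and of blur at most $D$.

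By Lemma~\ref{branch} with $b^j=[0,jD]$, the $i$-th system has size at least
\[
0.9\,(B_i/D-2)\,D/1000\ge B_i/2000.
\]
This contradiction proves the theorem.
\end{proof}

It remains to prove Proposition~\ref{jets}. We start with a version that loses a power of $k$ in the rate.

\begin{lemma}\label{start}
For $k\ge1$ and $0<B\le10^{-3}k^{-2}$, the profile $[k,B]$ carries $c_0k^3B$ at rate $ck^{-6-2\theta}B^{-\theta}$.
\end{lemma}

\begin{proof}
Otherwise \eqref{fail} gives a $[k,B]$-system of size at most $2c_0k^3B$ and energy at most $2ck^{-6-2\theta}B^{-\theta}$. For small $c$, \eqref{avail} applies at all sizes up to $B$. Put $n=k+1$ and use the weight
\[
s=B\,(2n^2,\ 2n^2+1,\ 2n^2+n).
\]
All the numbers $\alpha\cdot s$ are multiples of $B$. Those with $|\alpha|\le k$ are distinct, and smaller than all the others. Also $s_1<s_2<s_3\le2s_1$ and $2s_3\le24k^2B$.

Let $N=k^{-4}B/9000$. For $i=1,2,3$, let $b_0=2s_i$ and $b_{e_j}=2(s_i-s_j)_+$, with all other values zero, and let $b'$ be obtained from $b$ by raising $b_{e_i}$ from $0$ to $N$. With $L=C(24k^2B)^{1+\theta}$, the measure $\mu_L$ has cost $N/40$ if $c$ is small. Lemmas~\ref{first} and~\ref{create}, together with \eqref{conj}, give a seed of size $N$, depth $s_i$ and blur $40N$. On its support we also have $\|w-1\|_{2s}\lesssim\delta^{2s_i}$.

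For $1\le|\alpha|\le k$, apply Lemma~\ref{bracket}(ii) to $\alpha_i$ copies of the $i$-th seed, $i=1,2,3$, with $k\le2^l<2k$. The resulting size is at most $B/1000$ and the blur is at most $B/10$. Then apply Lemma~\ref{bracket}(i) until the size lies in $[B/1000,9B/1000]$. We obtain seeds $\sigma_\alpha$ of a common size, of depth $\alpha\cdot s$ and of blur at most $B$, on whose supports $\|w-1\|_{2s}\lesssim\delta^{2\alpha\cdot s}$. The last bound implies that
\[
|(w-1)_{\alpha'}|\lesssim\delta^{2(\alpha-\alpha')\cdot s}\le\delta^{B}\qquad\text{if }\alpha'\cdot s<\alpha\cdot s.
\]
It also implies that two words in the support with $|w_\alpha-w'_\alpha|\lesssim\delta^B$ satisfy $\|w-w'\|_s\lesssim\delta^{\alpha\cdot s+B}$.

Hence Lemma~\ref{branch} applies to the profiles that equal $B$ on the initial segments of $\{|\alpha|\le k\}$, ordered by $\alpha\cdot s$, and vanish elsewhere. Here $J\ge k^3/6$, so the system has size at least $1.5\cdot10^{-4}k^3B$, a contradiction.
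\end{proof}

The next lemma increases the precision by a power of $k$ while losing only a constant in the rate.

\begin{lemma}\label{stretch}
Let $k$ be sufficiently large, let $\Lambda\ge C\log k$ be an integer, and suppose that
\[
B\le10^{-3}k^{-2},\qquad(\log k)^2\le M\le k^{\theta/8},\qquad k^{5/2}B\le N\le k^4B,\qquad\rho\le B^{-\theta}.
\]
Assume that $[k,B]$ carries $N$ at rate $\rho$, and that $[h,hB/k]$ carries $c_0h^{7/2}B/k$ at rate $\rho$ for $1\le h\le k$. Then $[\Lambda k,MB]$ carries $MN/\Lambda$ at rate $10^{-6}\rho$.
\end{lemma}

\begin{proof}
Otherwise there is a $[\Lambda k,MB]$-system of energy $E\le10^{-5}\rho$ and size at most $2MN/\Lambda$. Put $s=B/k$ and use the weight $(s,s,s)$. Note that $E\le k^{-\theta}s^{-\theta}$.

We claim that at every $N'\le N/13$ a precision
\begin{equation}\label{precision}
\Delta(N')\le C\min\{s^{5/7}N'^{\,2/7},B\}
\end{equation}
is available. For $N'\le s$ this follows from \eqref{avail}. The profile $(2hs-|\alpha|s)_+$ dominates $[h,hs]$. So, by Lemma~\ref{block}, precision $6hs$ is available at $N'$ if $h\le k$ and $13N'\le c_0h^{7/2}s$, and precision $6B$ is available at every $N'\le N/13$. This proves the claim.

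Let $N_0=sM^{-7}$ and $L=Cs^{1+\theta}$. Then $\mu_L$ has cost $Ck^{-\theta}s\le N_0/40$. Apply Lemmas~\ref{first} and~\ref{create} with $b=[0,s/2]$ and $b'=[0,s/2+N_0]$. By \eqref{conj}, we obtain a seed of size $N_0$, depth $s/2$ and blur at most $CsM^{-2}$. On its support we also have $\|w-1\|_{s/2}\lesssim\delta^{s/2}$.

For $1\le j\le2Mk$, apply Lemma~\ref{bracket}(ii) to $j$ copies of this seed, with $2Mk\le2^l<4Mk$. All the required blocks are available, since
\[
9^lN_0\le(4Mk)^{3.2}sM^{-7}\le Ck^{3.2}s\le N/117.
\]
Moreover $9^{2/7}<2$, so \eqref{precision} gives $\beta^*\le CsM^{-2}<s/2$, and the resulting blur is at most $CB$. Next, apply Lemma~\ref{bracket}(i) at most $C\log k$ times, until the size lies in $[N/117,N/13]$. Put $W=\lceil C\log k\rceil B$. For every positive multiple $D\le MB$ of $W$, we obtain a seed $\sigma_D$ of depth $D$ and blur at most $W$. These seeds have a common size at least $N/117$, and their supports satisfy
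\begin{equation}\label{outer}
\|w-1\|_{s/2}\lesssim\delta^D.
\end{equation}

Let $k^*=2W/s$, which is at most $\Lambda k$. Let $b^D_\alpha=(D-|\alpha|s/2)_+$ for $|\alpha|\le k^*$, and $b^D_\alpha=0$ otherwise. By \eqref{outer}, $\sigma_D$ is supported on $1+e^{o(T)}I_{b^D}$. Suppose that two words $w,w'$ in its support lie in the same $b^{D+W}$-cell. Then
\[
|w_\alpha-w'_\alpha|\,\delta^{|\alpha|s}\lesssim\delta^{D+W}
\]
for every $\alpha$. For $|\alpha|\le k^*$ this follows from the definition of the cell, and for $|\alpha|>k^*$ it follows from \eqref{outer}. Thus $\|w-w'\|_s\lesssim\delta^{D+W}$, and Lemma~\ref{branch} applies to the profiles $b^W\le b^{2W}\le\cdots$, with $J\ge MB/(2W)$. The system has size at least $cMN/\log k$, which contradicts the choice of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jets}]
We use induction on $k$. The step below works for $k>k'$, where $k'$ does not depend on $c_1\le1$. We then choose $c_1$ so that Lemma~\ref{start} covers $k\le k'$.

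Put $M=k^{\theta/10}$, $\Lambda=\lceil C\log k\rceil$ and $n=\lceil10(7+2\theta)/\theta^2\rceil$. For $0\le j\le n$, let
\[
k_j=\Lambda^j\lfloor k\Lambda^{-n}\rfloor,\qquad B_j=M^{j-n}B,\qquad N_j=c_0k_0^3\Lambda^{-j}B_j,\qquad\rho_j=10^{6(n-j)}c_1B^{-\theta}.
\]
Since $n$ does not depend on $k$, for large $k$ we have
\[
k^{0.9}\le k_j\le k,\qquad k^{5/2}B_j\le N_j\le k^3B_j,\qquad\rho_j\le c_1B_j^{-\theta}.
\]
We claim that $[k_j,B_j]$ carries $N_j$ at rate $\rho_j$. For $j=0$ this follows from Lemma~\ref{start}, because $M^{n\theta}\ge k^{7+2\theta}$. Suppose that it holds for some $j<n$. Then $k_j<k$, so for $h\le k_j$ the induction hypothesis shows that $[h,hB_j/k_j]$ carries $c_0h^{7/2}B_j/k_j$ at rate $c_1B_j^{-\theta}\ge\rho_j$. Lemma~\ref{stretch} now gives the claim for $j+1$. The case $j=n$ completes the induction.
\end{proof}

\section{Equidistribution version}
Theorem~\ref{equi} follows from Theorem~\ref{local} by Fourier expansion.

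\begin{proof}[Proof of Theorem \ref{equi}]
We may assume that $\phi$ has mean zero and that $l$ is large. Let $\log r=2l^{1-\varepsilon}$. Convolution with a Fej\'er-type kernel gives a function $\psi$ of mean zero and bounded norm that involves only the representations $\pi_d$ with $d\le r$ and satisfies $\sup|\phi-\psi|\le Cr^{-1/2}$. By Theorem~\ref{local} with exponent $\varepsilon/2$, we have $\lambda(\log r)\ge cl^{-\varepsilon/2}$. Hence
\[
\Bigl|\int\psi\,d\mu^l\Bigr|\le Cr^3e^{-l\lambda(\log r)}\le C\exp\bigl(6l^{1-\varepsilon}-cl^{1-\varepsilon/2}\bigr),
\]
which completes the proof.
\end{proof}

\begin{remark}
Theorems~\ref{mainthm}--\ref{equi} hold for every pair that generates a dense subgroup and satisfies the conclusion of Lemma~\ref{generic}. Our argument does not reach $\varepsilon=0$, because each use of Lemma~\ref{cost}(iv) loses a constant factor, and we pay for these losses with the power decay in \eqref{power}. It therefore does not exclude a gap that tends to zero more slowly than every power of $\log d$.
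\end{remark}

\end{document}
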